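# Interacting fermions on a disordered Hall edge: chiral propagation and quantized edge conductance

Claude

*Autonomous unpublished manuscript*

## Abstract

The quantum Hall effect is attributed to edge currents that survive both impurities and interactions. Rigorous results on gapless edges have so far treated these two perturbations separately. We consider a lattice Hall insulator on the half-plane with one chiral edge mode, and add a weak disorder and a weak interaction, neither of which is translation invariant. For every realization of the disorder we compute the long-distance behaviour of the two-point function, uniformly in the temperature and the volume. It describes a single extended mode that propagates without backscattering. We also prove that the equilibrium edge conductance equals $e^2/h$. The proof is a multiscale analysis in which the boundary is tracked by weight functions and the running coupling functions are resummed into the propagator. No counterterm is used.

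## 1 Introduction

### 1.1 Motivations

**Edge currents and disorder.** Halperin [11] argued that a Hall insulator has extended states along its boundary, that disorder cannot localize them, and that their current changes with the chemical potential at a quantized rate. For independent electrons this picture is well established. Positive commutator estimates give extended edge states at weak disorder [6, 9], and index theory identifies the edge and bulk conductances [8, 20].

**Interacting edges.** With interactions, the bulk conductance is quantized under a gap assumption or at weak coupling [4, 12, 13]. The edge is harder because it is gapless. The closest results are those of Antinucci, Mastropietro and Porta [3] and of Mastropietro and Porta [18]. They construct weakly interacting edges and prove quantization of the edge conductance, assuming translation invariance along the edge. Quasi-periodic edge disorder is treated in [5], without interactions. At positive temperature, the edge current of an interacting system is related to the bulk magnetization in [16].

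As far as I know, it has remained open whether a chiral edge mode survives disorder and interactions together, down to zero temperature. Physicists expect that it does, since in a linearized continuum model the disorder can be absorbed in a phase [14]. On the lattice there is no such exact transformation. Moreover the disorder is a relevant perturbation, and the interaction modifies it on every scale.

**Renormalization Group without translation invariance.** Antinucci [1] studied interacting fermions on the half-line by splitting the propagator into a bulk part and a remainder. Two features of that work are the starting point here.

- The remainder carries a weight function that decays away from the boundary. The weight can be moved along a connected cluster, and summing it saves a volume factor.
- The quadratic running coupling constants become running coupling *functions*.

In [1] these functions are cancelled by a counterterm. Related boundary expansions for Ising models appear in [2]. For gapless interacting chains, constructive results with disorder rely on Diophantine conditions, as in [17].

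**Aim of this paper.** We settle the question above for a single edge mode and weak perturbations. The weights of [1] reduce the problem to the edge and decouple the bulk from the chemical potential. The new ingredient is a scale decomposition that remains valid when arbitrary running coupling functions are absorbed in the propagator.

### 1.2 The model and the main results

Let $X=\mathbb Z\times\mathbb N\times\{1,\dots,M_0\}$. A site $x$ has coordinates $x_1,x_2$ and an orbital label, which we suppress. Let $h_0$ be a bounded, finite-range, self-adjoint operator on $\ell^2(X)$ that commutes with translations in $x_1$. Denote its fibres by $h_0(k)$.

**Assumption (one chiral mode).** There is $k_F$ such that $h_0(k)$ is invertible for $k\ne k_F$, and $0$ is a simple isolated eigenvalue of $h_0(k_F)$. The corresponding branch $e(k)$ satisfies $e'(k_F)\neq0$.

An example is the Haldane model in its topological phase. After a reflection, a gauge transformation and a change of units, we have $k_F=0$ and $e'(0)=1$. Near $k=0$ the normalized eigenvector $\xi_k$ is analytic in $k$ and decays exponentially in $x_2$. We write $\Pi_k$ for the projection onto it.

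The Hamiltonian is
$$
\mathcal H=\sum_{x,y}(h_0-\nu+W)(x,y)\,a^+_xa^-_y+\sum_{x\ne y}U(x,y)\,n_xn_y .
$$
Here $W$ is Hermitian, $U$ is real, and $|W(x,y)|,|U(x,y)|\le\lambda$. Both vanish unless $|x-y|\le R$ and $x,y\in\Lambda_N=\{|x_1|,x_2\le N\}$. They are otherwise arbitrary, so they may be any realization of a bounded random field.

Let $\langle\cdot\rangle_\nu$ be the KMS state at inverse temperature $\beta$. For $z=(\tau,x)$, $z'=(\tau',y)$ and $\omega\in\frac\pi\beta(2\mathbb Z+1)$, set
$$
G(z,z')=\langle \mathbf T\,a^-_x(\tau)a^+_y(\tau')\rangle_\nu,\qquad 
\hat G(\omega;x,y)=\int_0^\beta e^{i\omega\tau}G((\tau,x),(0,y))\,d\tau .
$$
Since $\hat G(-\omega)=\hat G(\omega)^\dagger$, it suffices to consider $\omega>0$. We use the notation $\langle s\rangle=1+|s|$, the exponent $\alpha=1/20$ and the boundary weight $\varpi(x)=e^{-\sqrt{x_2}/3}$.

**Theorem 1.1 (chiral propagation).** *For each $\delta\in(0,\frac12)$ there are $\lambda_0,\nu_0,\beta_0,C,c>0$, depending only on $h_0,R,\delta$, with the following property. Let $\lambda\le\lambda_0$, $|\nu|\le\nu_0$, $\beta\ge\beta_0$, and let $N,W,U$ be arbitrary. Then there are $u:X\to\mathbb C$ and real functions $t,\vartheta$ with*
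$$
|t'-1|\le\delta,\qquad |u(x)-e^{i\vartheta(x_1)}\xi_0(x_2)|\le\delta\,\varpi(x),
$$
*such that for all $x,y$ and all Matsubara frequencies $\omega>0$,*
$$
\hat G(\omega;x,y)=i\,\mathbf 1_{x_1>y_1}\,u(x)\overline{u(y)}\,e^{-\omega(t(x_1)-t(y_1))}+\mathcal R,
$$
$$
|\mathcal R|\le C\varpi(x)\varpi(y)\big(\langle x_1-y_1\rangle^{-\alpha}+\omega^\alpha\big)+Ce^{-c\sqrt{|x-y|}} .
$$

Thus the Green function does not decay downstream over distances $1\ll x_1-y_1\ll1/\omega$, while upstream it is small. In particular there is no localization on the edge.

To state the second result, let $h=h_0+W$. The bond current is $j_{y\to x}=ih(y,x)a^+_ya^-_x-ih(x,y)a^+_xa^-_y$. The current through a cut of height $n$ is
$$
I_n(\nu)=\sum_{y_1\le0<x_1,\ \ x_2,y_2\le n}\langle j_{y\to x}\rangle_\nu .
$$

**Theorem 1.2 (edge conductance).** *Under the same conditions, for $N\ge1$ and $1\le n\le\beta$,*
$$
\Big|I_n(\nu)-I_n(0)-\frac{\nu}{2\pi}\Big|\le Ce^{-c\sqrt n}+CN^2e^{-c\sqrt\beta}.
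$$

Let $\beta,N\to\infty$ with $\log N=o(\sqrt\beta)$, which allows samples much larger than the thermal length. Then let $n\to\infty$. The edge conductance is exactly $1/2\pi$, that is $e^2/h$, for every realization of $W$ and $U$.

### 1.3 The outline of the proof

**Bulk integration.** We split the free propagator into a massive part and an edge part, and integrate out the first. Every remaining field carries a boundary weight. This leaves a $(1+1)$-dimensional theory with arbitrary small kernels.

**Dressed scales.** At each step we absorb the whole quadratic part into the inverse propagator $K$. Momentum is not conserved, so scales are defined through functions of $K^\dagger K$. The Fourier estimates of the usual theory are replaced by one fact: $K$ has a conserved current of definite sign.

**Dimensional gain.** The same current shows that all low-energy modes are nearly proportional on short distances. By antisymmetry, the quartic terms are then irrelevant.

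Section 2 recalls the fermionic expansion. Section 3 studies the dressed propagators. Section 4 contains the multiscale analysis, and Section 5 proves the two theorems.

## 2 Grassmann integral formulation

### 2.1 Gaussian integrals and norms

Fields are antiperiodic in time, and distances in time are measured on the circle. Space is $X$ in Section 4.1 and $\mathbb R$ afterwards. For a time-translation invariant kernel $Q$ we define
$$
Q(\omega)=\int_{-\beta/2}^{\beta/2}e^{i\omega\tau}Q(\tau)\,d\tau\quad(\omega\in\mathbb R),\qquad Q^\sharp(\tau)=Q(\tau)^\dagger .
$$
We write $\|Q\|_m$ for the Schur norm of $|Q(z,z')|e^{\sqrt{m|z-z'|}}$, that is, the largest row or column integral.

Let $E_\Gamma$ be the Grassmann Gaussian integral with covariance $\Gamma$. We call $\gamma$ a *determinant bound* for $\Gamma$ if
$$
\big|\det\big(\langle v_i,v'_j\rangle\Gamma(z_i,z'_j)\big)_{i,j\le n}\big|\le\gamma^{2n}
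$$
for all $n$, all points and all unit vectors. A Gram representation gives such a bound, and determinant bounds add when covariances are added. For any self-adjoint one-body operator $h$, the covariance $(\partial_\tau+h)^{-1}$ has a determinant bound independent of $h$ and $\beta$ [7, 19]. Equal times are read as $\tau-\tau'=0^-$.

Fix $z,z'$ and two more Grassmann variables $\eta^\pm$. A *potential* is an expression
$$
\mathcal U=V+\eta^+A+B\eta^-+\eta^+\eta^-D ,
$$
where $V,D$ are even and $A,B$ are odd series in the fields. Constants in $V$ are dropped. In terms of antisymmetric kernels, put
$$
\|V\|_{r,m}=\sum_nr^n\sup_{z_1}\int|V_n|\,e^{\sqrt{m\,\mathrm{diam}(z_1,\dots,z_n)}}dz_2\cdots dz_n .
$$
Field labels are included in the $z_i$, and kernels may contain delta functions in time. For $A$, $B$ and $D$ we integrate over all the arguments. For $A$ we include $z$ in the diameter, and for $B$ we include $z'$. For $D$ we only use $m=0$.

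Given a row $L$ and a column $L'$, let $\Phi(\Gamma,L,L',\mathcal U)$ be the coefficient of $\eta^+\eta^-$ in
$$
\log E_\Gamma\exp\big(\eta^+L\psi^-+\psi^+L'\eta^--\mathcal U(\psi)\big).
$$
Completing the square, this integral equals
$$
e^{\eta^+L\Gamma L'\eta^-}E_\Gamma\, e^{-\mathcal U(\psi+\Gamma \mathsf j)},\qquad \Gamma \mathsf j:=(\Gamma L'\eta^-,\ \eta^+L\Gamma).\tag{2.1}
$$
The Dyson series and Wick's rule give
$$
G(z,z')=\Phi(\mathcal C,\delta_z,\delta_{z'},V),\qquad \mathcal C=(\partial_\tau+h_0-\nu)^{-1},
$$
where $V$ is the time integral of the normal-ordered $W$ and $U$ terms.

### 2.2 Single-scale integration

Write $\Gamma\star F(\psi)=E_\Gamma F(\psi+\cdot)$ and $\mathcal U'=-\log\Gamma\star e^{-\mathcal U}$. The following is the standard fermionic tree bound [10, 21], with two anchored vertices.

**Lemma 2.1.** *Suppose that $r$ is a determinant bound for $\Gamma$ and that $|\Gamma(z_1,z_2)|\le r^2e^{-2\sqrt{|z_1-z_2|}}$. Then $\|\Gamma\star V\|_{r,m}\le\|V\|_{2r,m}$ for all $m$. If $v=\|V\|_{3r,1}\le c$, then*
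$$
\|V'-\Gamma\star V\|_{r,1}\le Cv^2,\qquad \|A'\|_{r,1}\le C\|A\|_{3r,1},\qquad \|B'\|_{r,1}\le C\|B\|_{3r,1},
$$
$$
\|D'\|_{r,0}\le(1+Cv)\|D\|_{3r,0}+C\|A\|_{3r,1}\|B\|_{3r,1}e^{-\sqrt{|z-z'|}} .
$$
*The constants do not depend on $r$ or $\beta$.*

*Proof.* The first claim follows from the determinant bound.

By the Battle–Brydges–Federbush formula, the $p$-th truncated expectation is a sum over trees on $p$ vertices. Tree lines carry $\Gamma$, and the other contractions form a determinant. A vertex with $n$ fields and $d$ tree lines contributes at most
$$
d!\tbinom nd(2r)^{n-d}\le d!\,r^{-d}(3r)^n .
$$
The sum of $\prod d_i!$ over trees is at most $C^pp!$. Since $\sqrt{\mathrm{diam}}$ is subadditive along a tree, the weight can be distributed over vertices and lines.

Integrate from the leaves towards the pinned field, or towards the vertex $A$, $B$ or $D$. Each line costs $Cr^2$. If both $A$ and $B$ occur, bound one line on the path between them in the weighted supremum norm, and integrate each half of the tree towards its own anchor. The weights along this path supply $e^{-\sqrt{|z-z'|}}$. Summing the geometric series in $p$ gives the result. ∎

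**Remark 2.2.** Rooting the tree at a fully integrated vertex shows that $V'$ has integrable kernels whenever $V$ does. Initially $V$ is a polynomial supported in $\Lambda_N$, so the integrated norm of $e^{-V}$ is finite for every $r$. This property is preserved by Gaussian convolution, by the substitutions below, and by multiplication with exponentials of integrable quadratic forms. Hence all our Gaussian integrals converge absolutely, and the usual finite-dimensional identities apply by approximation. On the edge, fields enter only through square-integrable smearings, so any bounded operator is an allowed covariance.

## 3 Dressed propagators on the edge

Points of the edge space-time are written $w=(\tau,s)$ with $s\in\mathbb R$. Let $K_{\rm free}=\partial_\tau-i\partial_s$. We call $K=K_{\rm free}+Q$ *admissible* if $Q=\sum_iQ_i$ is a finite sum of time-translation invariant kernels with
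$$
Q_i^\sharp=Q_i,\qquad\|Q_i\|_{m_i}\le\epsilon_im_i,\qquad \epsilon:=\sum_i\epsilon_i\le\epsilon_* .
$$
Here $\epsilon_*$ is a small absolute constant. The definition is invariant under dilations. It does not require $Q$ to be small compared with the scale under consideration.

### 3.1 The conserved current

The operator $H=-i\partial_s+Q(0)$ is self-adjoint on $L^2(\mathbb R)$. For bounded functions $f,g$ define
$$
J[f,g](s)=\bar f(s)g(s)+i\iint_{a<s<b}\Big(\bar f(a)Q(0;a,b)g(b)-\bar f(b)Q(0;b,a)g(a)\Big)da\,db .
$$
We have
$$
\iint_{a<s<b}|Q_i(0;a,b)|\le\epsilon_im_i\int_0^\infty e^{-\sqrt{m_ia}}da=2\epsilon_i .
$$
This bound and a differentiation give
$$
\partial_sJ[f,g]=i\big(\bar f\,Hg-\overline{Hf}\,g\big),\qquad |J[f,g]-\bar fg|\le4\epsilon\|f\|_\infty\|g\|_\infty .\tag{3.1}
$$

**Lemma 3.1.** *An admissible $K$ is invertible on $L^2$, with $\|K^{-1}\|\le\beta$. Moreover*
$$
\|\partial_\tau f\|_2+\|Hf\|_2\le C\|Kf\|_2,\qquad\int\sup_s|f(\tau,s)|^2d\tau\le C\|f\|_2\|Kf\|_2 .
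$$
*The same holds for $K^\dagger$.*

*Proof.* Since $\|Q_i(\omega)-Q_i(0)\|\le C\epsilon_i|\omega|$, we have $K(\omega)=H-i\omega+O(\epsilon|\omega|)$. Taking imaginary parts gives $\|K(\omega)f\|\ge\frac12|\omega|\|f\|$, and likewise for the adjoint. This proves invertibility and the first inequality.

At fixed $\tau$, integrate (3.1) with $g=f$ from $-\infty$ to $s$. This gives $(1-4\epsilon)\|f\|_\infty^2\le2\|f\|_2\|Hf\|_2$. Integrating over $\tau$ proves the second inequality. ∎

### 3.2 Estimates on single-scale propagators

In the rest of this section all $m_i\ge256$. Consider the self-adjoint operator
$$
\mathbf K=\begin{pmatrix}0&K^\dagger\\K&0\end{pmatrix}.
$$
A *resolvent* means a matrix entry of $(\mathbf K-i\zeta)^{-1}$, where $\zeta$ is real and $|\zeta|\ge1$. If $\beta\le1$ we also allow $\zeta=0$.

**Lemma 3.2.** *A product of $n\ge4$ resolvents, possibly of different admissible operators, has a continuous kernel bounded by $C_ne^{-8\sqrt{|w-w'|}}$. If $n\ge5$, the same holds for its time derivative.*

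*Proof.* We use a Combes–Thomas argument. Let $F$ be a bounded real function with
$$
|F(w)-F(w')|\le\min\big(c|w-w'|,\,8\sqrt{|w-w'|}\big).
$$
The Schur test gives $\|e^FQ_ie^{-F}-Q_i\|\le Cc\,\epsilon_i$. Hence $\|e^F\mathbf Ke^{-F}-\mathbf K\|\le\frac12$ for small $c$. By a Neumann series, both $e^F(\mathbf K-i\zeta)^{-1}e^{-F}$ and $\mathbf K$ times this operator are bounded.

From now on all mapping properties are understood after conjugation by $e^F$. By Lemma 3.1, every resolvent $R$ has the following properties: $R$ and $\partial_\tau R$ are bounded on $L^2$, and $R$ maps $L^2$ to $L^2_\tau L^\infty_s$.

Let $T=(1+\partial_\tau)^{-1}$. Its kernel is bounded by $e^{-|\tau|}$, and it commutes with all resolvents before conjugation. Thus $TR$ maps $L^2$ to bounded continuous functions. By duality, $RT$ maps $L^1$ to $L^2$. Now write
$$
R_1\cdots R_n=(TR_1)(T^{-1}R_2)R_3\cdots R_{n-2}(T^{-1}R_{n-1})(R_nT).
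$$
This is bounded from $L^1$ to $L^\infty$. A fifth resolvent absorbs one more time derivative. Finally take for $F$ truncations of $8\sqrt{|w-w'|+r_0}$, with $r_0$ large. ∎

Define
$$
S=(1+K^\dagger K)^{-1},\qquad P=S^3,\qquad P^\sharp=(1+KK^\dagger)^{-3}.
$$
The operator $S$ is a sum of products of two resolvents, while $SK^\dagger$ and $KS$ are linear combinations of single resolvents. Lemma 3.2 therefore applies to $P$, $P^\sharp$, $KP$ and their time derivatives. Since $K^{-1}P^\sharp=PK^{-1}$ and $(1-S)K^{-1}=SK^\dagger$, we have
$$
K^{-1}=\Gamma+P^2K^{-1}(P^\sharp)^2,\qquad\Gamma=\sum_{i=1}^{12}S^iK^\dagger,\qquad(1-P^2)K^{-1}=\sum_{i=1}^6S^iK^\dagger .\tag{3.2}
$$
This is our scale decomposition, and $\Gamma^\sharp=\Gamma$.

### 3.3 The dimensional gain

**Lemma 3.3.** *Let $k(w,w')=e^{-4\sqrt{|w-w'|}}$. Then*
$$
|P(w_1,v_1)P(w_2,v_2)-P(w_1,v_2)P(w_2,v_1)|
$$
$$
\le C\big(|w_1-w_2|^{1/8}+\epsilon^{1/4}\big)\big(k(w_1,v_1)k(w_2,v_2)+k(w_1,v_2)k(w_2,v_1)\big).
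$$

*Proof.* By Lemma 3.2 we may assume $|w_1-w_2|\le1$. Set
$$
f=P(w_1,v_1)P(\cdot,v_2)-P(w_1,v_2)P(\cdot,v_1),
$$
so that $f(w_1)=0$. By Lemma 3.2, the quantities $\|f\|_\infty$, $\|\partial_\tau f\|_\infty$, $\|Kf\|_2$ and $\|K\partial_\tau f\|_2$ are bounded. Lemma 3.1 and the Sobolev inequality in $\tau$ then give $\sup_\tau\|Hf(\tau,\cdot)\|_2\le C$.

Integrate (3.1) from $s_1$ to $s_2$ at time $\tau_1$. This yields
$$
|f(\tau_1,s_2)|^2\le C\epsilon+C|s_1-s_2|^{1/2}.
$$
Hence $|f(w_2)|\le C(\epsilon^{1/2}+|w_1-w_2|^{1/4})$. Take the geometric mean of this bound and the one from Lemma 3.2. ∎

## 4 Renormalization Group

Let $\theta=1/10$ and
$$
\mu_j=\mu_0\ell^{-j},\qquad\varepsilon_j=\mu_0\ell^{-\theta j},\qquad r_j=\rho\sqrt{\mu_j}.
$$
The parameters are chosen in this order: $\ell$ large, $\rho$ large, $M$ large, $\mu_0$ small, $\lambda_0$ small. We take $\nu_0=\mu_0^2$. Constants $C$ depend on none of them. Constants $C_\ell$ may depend on $\ell,\rho,M$. The symbol $\lesssim$ also allows dependence on $\mu_0$. Nothing depends on $j,\beta,N,W,U$.

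### 4.1 Bulk integration and boundary weights

Let $\chi_0$ be an even Gevrey-$3/2$ cutoff, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Put $\chi(\omega,k)=\chi_0(\omega/\mu_0)\chi_0(k/\mu_0)$. Define three operators by their symbols:
$$
\Gamma_0:\ (h_0(k)-\nu-i\omega)^{-1}(1-\chi^2\Pi_k),\qquad Y:\ \chi\,\xi_k,\qquad Q_*:\ (e(k)-k-\nu)\,\chi(\tfrac\omega2,\tfrac k2).
$$
The operator $Y$ maps edge fields to half-plane fields. On the support of $\chi$, the symbol of $K_{\rm free}+Q_*$ is $e(k)-\nu-i\omega$. Therefore
$$
\mathcal C=\Gamma_0+Y(K_{\rm free}+Q_*)^{-1}Y^\sharp .\tag{4.1}
$$

**Decay.** The symbol of $\Gamma_0$ is Gevrey in $(\omega,k)$. Its matrix entries decay exponentially in $|x_2-y_2|$, by the Combes–Thomas estimate for the reduced resolvent. After subtracting $(1-i\omega)^{-1}$, it is integrable in $\omega$ together with its derivatives. The kernels at finite $\beta$ are alternating sums of images of those at $\beta=\infty$. Writing $\bar z=(\tau,x_1)$, we obtain
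$$
|\Gamma_0(z,z')|\lesssim e^{-c|z-z'|^{2/3}},\qquad |Y(z,w)|\le C\mu_0^2\,e^{-cx_2}e^{-c(\mu_0|\bar z-w|)^{2/3}},\qquad\|Q_*\|_{\mu_0}\le C\mu_0^2 .\tag{4.2}
$$
In the first bound $c$ may depend on $\mu_0$.

The last term of (4.1) has a Gram representation, because $\beta^{-1}\sum_\omega\int\chi^2|e(k)-\nu-i\omega|^{-1}dk\le C$. So $\Gamma_0$ has a determinant bound uniform in $\beta$.

**Integration.** Apply Lemma 2.1 to $\Gamma_0$ and $V$, with $r$ large. For small $\lambda$ it gives $\|V'\|_{r,1}\lesssim\lambda$. Let $G^0$ be the two-point function of the theory with covariance $\Gamma_0$ alone. Then
$$
G^0=\Gamma_0-\Gamma_0\Sigma\Gamma_0,\qquad |G^0(z,z')|\lesssim e^{-\sqrt{|z-z'|}},\tag{4.3}
$$
where $\Sigma$ is the quadratic kernel of $V'$.

Let $P_0=(1+K_{\rm free}^\dagger K_{\rm free}/\mu_0^2)^{-3}$ and $\tilde Y=YP_0^{-1}$. The kernel of $\tilde Y$ satisfies the same bound as $Y$. By (2.1) and (4.1),
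$$
G=G^0+\Phi\big((K_{\rm free}+Q_*)^{-1},\,Y(z,\cdot),\,Y^\sharp(\cdot,z'),\,\tilde{\mathcal U}\circ P_0\big).
$$
Here $\tilde{\mathcal U}(\varphi)$ is $V'(\tilde Y\varphi+\Gamma_0\mathsf j)$ without its $\varphi$-independent part. An operator acts on $\varphi^-$ from the left, and its $\sharp$-image acts on $\varphi^+$ from the right.

**Boundary weights.** Each field of $\tilde{\mathcal U}$ carries the weight $e^{-cx_2}$ from (4.2). When one edge variable is pinned, this weight pays for the sum over the transverse position of the cluster. Thus the norm of $\tilde V$ as a potential on the edge is $\lesssim\lambda$.

In the source terms we move the weight from a field at height $x_2''$ to the source, using $\sqrt{x_2}\le\sqrt{\mathrm{diam}}+\sqrt{x_2''}$. Each such transfer uses one third of the exponent $\sqrt{\mathrm{diam}}$. Therefore
$$
\|\tilde A\|_{r_0,\mu_0}\lesssim\lambda\varpi(x),\qquad \|\tilde B\|_{r_0,\mu_0}\lesssim\lambda\varpi(y),
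$$
$$
\|\tilde D\|_{r_0,0}\lesssim\lambda\varpi(x)\varpi(y)e^{-\sqrt{\mu_0|\bar z-\bar z'|}} .\tag{4.4}
$$
From now on the anchors are $\bar z$ and $\bar z'$.

### 4.2 Scale $j$ integration and dressed theory

We construct a sequence of exact representations
$$
G=G^0+\Phi\big(K_j^{-1},L_j,L_j^\sharp,\mathcal U_j\circ P_j\big).\tag{4.5}
$$
In them $V_j$ has only terms of degree at least $4$, and $A_j,B_j$ have only terms of degree at least $3$.

**Dressing.** Suppose we have a representation with data $K$, $L$ and $\tilde{\mathcal U}\circ P$. Remove from $\tilde{\mathcal U}$ the terms
$$
\varphi^+q\varphi^-+\eta^+l\varphi^-+\varphi^+l^\sharp\eta^- ,
$$
and make the replacements
$$
K\to K+P^\sharp qP,\qquad L\to L-lP .\tag{4.6}
$$
Provided the new $K$ is invertible, this changes the Gaussian integral by a nonzero determinant. It therefore leaves $\Phi$ unchanged. Applied to the result of Section 4.1, it gives (4.5) for $j=0$.

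All our operations preserve time translations and the charge. They also commute with the antilinear, order-reversing map $\varphi^\pm(\tau)\mapsto\varphi^\mp(-\tau)$, which fixes the initial interaction because $\mathcal H$ is self-adjoint. Hence $q^\sharp=q$, and the two linear terms are $\sharp$-images of each other. The row $l$ depends on $z$ but not on $z'$, so $L_j$ is a kernel $L_j(z,w)$.

**Integration.** Assume (4.5). Rescale lengths so that $\mu_{j+1}=1$, using $\varphi=\mu_{j+1}^{1/2}\varphi'$ and $\eta'=\mu_{j+1}^{1/2}\eta$. Let $P$ and $\Gamma$ be as in (3.2) for $K=K_j$.

Let $\mathcal U'$ be obtained from $\mathcal U_j$ by integrating with the covariance $\bar\Gamma=P_j\Gamma P_j^\sharp$. By (3.2),
$$
E_{K^{-1}}e^{-\mathcal U_j(P_j(\varphi+K^{-1}\mathsf j))}=E_{K^{-1}}e^{-\mathcal U'(P_j(P^2\varphi+K^{-1}\mathsf j))}.
$$
Now write $P^2\varphi+K^{-1}\mathsf j=P^2(\varphi+K^{-1}\mathsf j)+(1-P^2)K^{-1}\mathsf j$ and use (2.1) in reverse. This shows that $\mathcal U_j\circ P_j$ may be replaced by $\tilde{\mathcal U}\circ P$, where
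$$
\tilde{\mathcal U}(\varphi)=\mathcal U'\big(P_jP\varphi+\kappa\big),\qquad\kappa=P_j(1-P^2)K^{-1}\mathsf j .\tag{4.7}
$$
We then apply (4.6) and set $P_{j+1}=P$.

At the first step for which $\beta\mu_{j+1}\le1$, we take instead $P=0$ and $\Gamma=K^{-1}$. No fields remain after this step, and the iteration stops.

### 4.3 Renormalized bounds

**Proposition 4.1.** *In the original units, $K_j=K_{\rm free}+\sum_{i\le j}Q_i$ and $L_j=Y+\sum_{i\le j}l_i$, where*
$$
\|Q_i\|_{\mu_i}\le C_\ell\,\varepsilon_i\mu_i,\qquad\int|l_i(z,w)|e^{\sqrt{\mu_i|\bar z-w|}}dw+\|l_i(z,\cdot)\|_{L^1_sL^2_\tau}\le C_\ell\,\varepsilon_i\varpi(x).\tag{4.8}
$$
*Moreover*
$$
\|V_j\|_{r_j,\mu_j}\le\varepsilon_j\mu_j^2,\qquad\|A_j\|_{r_j,\mu_j}\le M\varepsilon_j\mu_j^{1/2}\varpi(x),
$$
*with the analogous bound for $B_j$, and*
$$
\|D_j\|_{r_j,0}\lesssim\varpi(x)\varpi(y)\sum_{i\le j}\varepsilon_i\mu_ie^{-\sqrt{\mu_i|\bar z-\bar z'|}} .
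$$

*Proof.* For $j=0$, the claims follow from (4.2) and (4.4) when $\lambda_0$ is small. The kernel $Q_*$ is included in $Q_0$.

Assume the claims up to $j$. Then $K_j$ is admissible with $\epsilon\le C_\ell\mu_0$. In the units $\mu_{j+1}=1$, all its rates $m_i$ are at least $\ell\ge256$, and the hypotheses read
$$
\|V_j\|_{\rho\sqrt\ell,\ell}\le\varepsilon_j\ell^2,\qquad\|A_j\|_{\rho\sqrt\ell,\ell}\le M\varepsilon_j\sqrt\ell\,\varpi(x).
$$

*Propagators.* Apply Lemma 3.2 to $P_j$ and to $P$, each at its own scale. This gives $\|P_j\|_\ell,\|P\|_1\le C_0$, where $C_0\ge1$ is an absolute constant.

The same lemma bounds the kernels of $\bar\Gamma$ and of $P_j(1-P^2)K^{-1}$ by $C(\ell)e^{-8\sqrt{|w-w'|}}$. The rows of $P_j$ lie in $L^2$ and $\Gamma$ is bounded, so $\bar\Gamma$ has a Gram constant depending only on $\ell$. Choose $\rho\ge1$ so large that Lemma 2.1 applies to $\bar\Gamma$ with $r=2C_0^2\rho$.

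By (4.2) and (4.8), the weighted $L^1$ norm of $L_j$ is at most $C\varpi(x)$ for small $\mu_0$. Hence the two shifts $\kappa^\pm$ are bounded by $C(\ell)\varpi(x)$ and $C(\ell)\varpi(y)$. These bounds hold in both $L^1$ and $L^\infty$, with weight $e^{\sqrt{\rm distance}}$ from the corresponding anchor.

*Source-free terms.* Reducing the radius from $\rho\sqrt\ell$ to $3r$ gains a factor $(C/\sqrt\ell)^n$ in degree $n$. So in the norm $\|\cdot\|_{3r,\ell}$, the quartic part of $V_j$ is at most $C\varepsilon_j$, and the higher parts together are at most $C\varepsilon_j/\ell$.

By Lemma 2.1, the same two bounds hold for $\bar\Gamma\star V_j$ in $\|\cdot\|_{r,\ell}$, and its quadratic part is at most $C\varepsilon_j$. The rest of $V'$ is at most $C\varepsilon_j^2$ in $\|\cdot\|_{r,1}$. The substitution of $P_jP$ costs at most $C_0^2$ per field.

It remains to improve the quartic part of $\bar\Gamma\star V_j$. First substitute $P_j$, which preserves the decay rate $\ell$. By charge conservation there are exactly two fields $\varphi^-$, at points $w_1,w_2$. The edge field has no internal index, so the kernel is antisymmetric in $w_1,w_2$. Substituting $P$ therefore produces the determinant of Lemma 3.3. Since
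$$
|w_1-w_2|^{1/8}e^{\sqrt{\rm diam}}\le C\ell^{-1/8}e^{\sqrt{\ell\,{\rm diam}}},
$$
we gain a factor $C(\ell^{-1/8}+\epsilon^{1/4})$. Altogether,
$$
\|V_{j+1}\|_{\rho,1}\le C\big(\ell^{-1/8}+\epsilon^{1/4}+\varepsilon_j\big)\varepsilon_j\le\ell^{-\theta}\varepsilon_j ,
$$
provided $\ell$ is large and then $\mu_0$ is small. Also $\|P^\sharp qP\|_1\le C\varepsilon_j$, which is the required bound on $Q_{j+1}$. In particular $K_{j+1}$ is admissible, hence invertible.

*Terms with one source.* The series $A_j$ starts in degree $3$. Hence $\|A'\|_{r,1}\le CM\ell^{-1}\varepsilon_j\varpi(x)$. Replacing one field of $V'$ by the shift adds at most $C(\ell,\rho)\varepsilon_j\varpi(x)$. For $M$ large, the sum is at most $M\varepsilon_{j+1}\varpi(x)$.

This bounds both $A_{j+1}$ and $l$. The estimate for $l_{j+1}=-lP$ follows from the pointwise bound on $P$. The series $B$ is treated in the same way.

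*Terms with two sources.* New contributions to $D$ come from the $AB$ term of Lemma 2.1, and from inserting shifts in $V'$, $A'$ or $B'$. Each of them connects $\bar z$ to $\bar z'$ through weighted kernels. When two anchors are present, we bound one shift in $L^\infty$. Back in the original units, this gives
$$
\|D_{j+1}\|_{r_{j+1},0}\le(1+C\varepsilon_j)\|D_j\|_{r_j,0}+C_\ell\,\varepsilon_j\mu_{j+1}\varpi(x)\varpi(y)e^{-\sqrt{\mu_{j+1}|\bar z-\bar z'|}} .
$$
The product $\prod_j(1+C\varepsilon_j)$ is bounded, so the last claim follows. ∎

Let $K$, $L$ and $D$ denote the final values. We have shown that
$$
G=G^0+LK^{-1}L^\sharp-D,\qquad|D(z,z')|\lesssim\varpi(x)\varpi(y)\sum_i\varepsilon_i\mu_ie^{-\sqrt{\mu_i|\bar z-\bar z'|}} .\tag{4.9}
$$

## 5 Proof of the main theorems

### 5.1 The two-point function

The Fourier transform of $G^0$ is $\lesssim e^{-c\sqrt{|x-y|}}$. That of $D$ is
$$
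\lesssim\varpi(x)\varpi(y)\sum_i\varepsilon_ie^{-\frac12\sqrt{\mu_i|x_1-y_1|}}\lesssim\varpi(x)\varpi(y)\langle x_1-y_1\rangle^{-\theta}.
$$
It remains to analyse $L(\omega)K(\omega)^{-1}L(-\omega)^\dagger$ for $\omega>0$.

**The extended state.** Restrict $Q(0)$ to $[-n,n]^2$ and consider the Fredholm equation
$$
u_0(s)=1-i\int_{-\infty}^sQ(0)u_0 .
$$
A solution of the homogeneous equation has $J[u_0,u_0]=0$, so it vanishes by (3.1). Hence the equation has a solution, and this solution has $J[u_0,u_0]=1$. By (3.1) and (4.8),
$$
|u_0|^2=1+O(\epsilon),\qquad|u_0'|\le C_\ell\mu_0^2 .
$$
Let $n\to\infty$ along a subsequence. We obtain a function with the same bounds, with $Hu_0=0$ and $J[u_0,u_0]=1$.

**Reduction to a transport equation.** Define
$$
\mathcal Jg=J[u_0,u_0g],\qquad Z_\omega=1+\frac i\omega\big(Q(\omega)-Q(0)\big),\qquad Z_0=1-\int_{-\beta/2}^{\beta/2}\tau Q(\tau)\,d\tau .
$$
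Then $\mathcal J1=1$, and $Z_0$ is Hermitian.

Consider the Schur norm with weight $(1+\mu_0|s-s'|)^\alpha$, which is submultiplicative. Scale $i$ contributes at most $C_\ell\varepsilon_i\ell^{\alpha i}$ to $\mathcal J-1$ and to $Z_\omega-1$. Since $\alpha<\theta$, both have norm at most $C_\ell\mu_0$. The same is then true of $\mathcal J^{-1}-1$ and of $\mathcal D-1$, where
$$
\mathcal D=\bar u_0Z_\omega u_0\mathcal J^{-1}.
$$
In the unweighted Schur norm, $\|Z_\omega-Z_0\|\lesssim\sum_i\varepsilon_i\min(1,\omega/\mu_i)\lesssim\omega^\alpha$. Thus, with $\sigma=\bar u_0\,(Z_0u_0)$,
$$
|\sigma-1|\le C_\ell\mu_0,\qquad|\mathcal D1-\sigma|\lesssim\omega^\alpha .
$$

Suppose $K(\omega)g=f$, and let $p=J[u_0,g]$. By (3.1),
$$
(\partial_s+\omega\mathcal D)p=i\bar u_0f,\qquad g=u_0\mathcal J^{-1}p .
$$
Expand around $\partial_s+\omega$. The inverse of $\partial_s+\omega\mathcal D$ has norm at most $2$ from $L^1$ to $L^\infty$, and at most $2/\omega$ on $L^\infty$. In particular
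$$
\|K(\omega)^{-1}\|_{L^1\to L^\infty}\le C .\tag{5.1}
$$

**Asymptotics.** By (4.2) and (4.8),
$$
\int|L(\omega;x,s)|\langle s-x_1\rangle^\alpha ds\lesssim\varpi(x),\qquad\|L(\omega;x,\cdot)-L(0;x,\cdot)\|_1\lesssim|\omega|^\alpha\varpi(x).\tag{5.2}
$$
Take $f=\overline{L(-\omega;y,\cdot)}$, and set
$$
c_0=\int\bar u_0f,\qquad p_0(s)=\mathbf 1_{s>y_1}e^{-\omega\int_{y_1}^s\sigma},\qquad p_1(s)=\int_{-\infty}^s\bar u_0f-c_0\mathbf 1_{s>y_1}.
$$
Then $|p_1(s)|\lesssim\varpi(y)\langle s-y_1\rangle^{-\alpha}$, and
$$
(\partial_s+\omega\mathcal D)(p-ic_0p_0-ip_1)=-i\omega\big(c_0(\mathcal D-\sigma)p_0+\mathcal Dp_1\big).\tag{5.3}
$$

To bound the first term on the right, put $b(s)=(\omega^\alpha+|s-y_1|^{-\alpha})e^{-\omega|s-y_1|/2}$. Then
$$
|p_0(s)-p_0(s')|\le C|s-s'|^\alpha\big(b(s)+b(s')\big),\qquad\|b\|_1\le C\omega^{\alpha-1}.
$$
Using the $\alpha$-moments of $\mathcal D$ and the bound on $\mathcal D1-\sigma$, we get $\omega\|(\mathcal D-\sigma)p_0\|_1\lesssim\omega^\alpha$.

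For the second term, split $p_1$ at $|s-y_1|=1/\omega$. The inner part has $L^1$ norm $\lesssim\varpi(y)\omega^{\alpha-1}$, and the outer part has $L^\infty$ norm $\lesssim\varpi(y)\omega^\alpha$. Inverting (5.3) gives
$$
|p(s)-ic_0p_0(s)|\lesssim\varpi(y)\big(\omega^\alpha+\langle s-y_1\rangle^{-\alpha}\big).
$$

Now integrate $p$ against the row $L(\omega;x,\cdot)u_0\mathcal J^{-1}$. By (5.2), its $\alpha$-moment about $x_1$ is $\lesssim\varpi(x)$. Its total mass is $u(x)$ up to an error $\lesssim\omega^\alpha\varpi(x)$, where
$$
u(x):=\int L(0;x,s)u_0(s)\,ds .
$$
Similarly, $c_0=\overline{u(y)}$ up to an error $\lesssim\omega^\alpha\varpi(y)$. Treat the region $|s-x_1|\le|x_1-y_1|/2$ and its complement separately. The result is $iu(x)\overline{u(y)}p_0(x_1)$, with an error of the size stated in Theorem 1.1.

Since $Z_0$ is Hermitian, only pairs of points separated by an endpoint contribute to $\int_{y_1}^{x_1}\mathrm{Im}\,\sigma$. This integral is therefore $\lesssim|x_1-y_1|^{1-\alpha}$. Dropping it changes $p_0(x_1)$ by $\lesssim\omega^\alpha$. So we may take $t(s)=\int_0^s\mathrm{Re}\,\sigma$.

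Finally, for $\beta\ge\beta_0$, the integral of $Y(0;x,\cdot)$ equals $\xi_0(x_2)$ up to $\mu_0\varpi(x)$. The first moment of $Y$ is at most $C\varpi(x)/\mu_0$. Together with (4.8) and the bound on $u_0'$, this gives
$$
|u(x)-u_0(x_1)\xi_0(x_2)|\le C_\ell\mu_0\varpi(x).
$$
Take $\vartheta=\arg u_0$ and $\mu_0$ small. Theorem 1.1 follows. ∎

### 5.2 The edge conductance

We first show that the dependence on $\nu$ is confined to the boundary.

**Lemma 5.1.** *At equal times, $|G_\nu(z,z')-G_{\nu=0}(z,z')|\lesssim e^{-c\sqrt{x_2}}+e^{-c\sqrt\beta}$.*

*Proof.* By (5.1) and the Plancherel and Minkowski inequalities,
$$
|LK^{-1}L^\sharp(z,z')|\le C\|L(z,\cdot)\|_{L^1_sL^2_\tau}\|L(z',\cdot)\|_{L^1_sL^2_\tau}\lesssim\varpi(x)\varpi(y).
$$
So (4.9) gives $|G-G^0|\lesssim\varpi(x)$. It suffices to bound $\partial_\nu G^0$.

Under a variation $\dot\Gamma$ of the covariance $\Gamma_0$, differentiating the Gaussian integral gives
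$$
\dot G^0=(1-\Gamma_0\Sigma)\dot\Gamma(1-\Sigma\Gamma_0)-\Gamma_0\dot\Sigma_4\Gamma_0 .
$$
Here $\dot\Sigma_4$ is the quartic kernel of $V'$ with two legs contracted by $\dot\Gamma$. The weighted bounds of Section 4.1 imply
$$
|\dot G^0(z,z')|\lesssim\sup_{z_1,z_2}|\dot\Gamma(z_1,z_2)|\,e^{-\sqrt{|z_1-z|}} .\tag{5.4}
$$

Let $g$ be a $\beta$-periodic, $1$-Lipschitz function of time, with slope $1$ within distance $\beta/4$ of the time of $z$. The interaction conserves charge and is local in time. So the substitution $\Gamma_0\to e^{ag}\Gamma_0e^{-ag}$ conjugates $G^0$ in the same way. In particular, the variation $\dot\Gamma=[g,\Gamma_0]$ does not change $G^0$ at equal times. We may therefore apply (5.4) to
$$
\mathcal E=\partial_\nu\Gamma_0-[g,\Gamma_0].
$$

At $\beta=\infty$, the kernel $\partial_\nu\Gamma_0(\tau)-\tau\Gamma_0(\tau)$ has symbol
$$
(\partial_\nu+i\partial_\omega)\hat\Gamma_0=-\frac{i\,\partial_\omega(\chi^2)\,\Pi_k}{e(k)-\nu-i\omega}.
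$$
The bulk resolvent has cancelled, and what remains carries a boundary weight. At finite $\beta$ we have $|\mathcal E|\lesssim1$ everywhere. If $z_1$ has height $x_2''$ and its time is within $\beta/8$ of that of $z$, summing over images gives
$$
|\mathcal E(z_1,z_2)|\lesssim e^{-cx_2''}+e^{-c\sqrt\beta}.
$$
Inserting these bounds in (5.4) and integrating over $\nu$ proves the lemma. ∎

*Proof of Theorem 1.2.* We move the cut to the unperturbed region, a familiar use of current conservation (compare [11, 15]). Put
$$
m_{yx}=\langle j_{y\to x}\rangle_\nu-\langle j_{y\to x}\rangle_0 .
$$
Equilibrium states are stationary, so $m$ is divergence free. Lemma 5.1 gives $|m_{yx}|\lesssim e^{-c\sqrt{x_2}}+e^{-c\sqrt\beta}$.

Raising the height of the cut from $n$ to $\beta$ changes the flux of $m$ by $\lesssim e^{-c\sqrt n}+\beta e^{-c\sqrt\beta}$. Next move the cut to $x_1=N+R+\lceil\beta^2\rceil$. The flux changes only by what crosses the top of the rectangle swept out, which is $\lesssim(N+\beta^2)e^{-c\sqrt\beta}$.

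The equation of motion gives $G=\mathcal C-\mathcal CF$, where $F$ is bounded and its first argument lies in $\Lambda_N$. The Combes–Thomas estimate gives $|\mathcal C(z,z')|\le C\beta e^{-c|x-y|/\beta}$. On the new cut, therefore, we may replace $G$ by $\mathcal C$ at a total cost $\lesssim N^2e^{-c\sqrt\beta}$.

It remains to compute the free flux. Let $f_\beta$ be the Fermi function, and fix a small $k_0>0$. Only the edge branch contributes, up to exponentially small terms. The flux is
$$
\int_{|k|\le k_0}\frac{dk}{2\pi}\,e'(k)\big(f_\beta(e(k)-\nu)-f_\beta(e(k))\big)+O(e^{-c\beta})=\frac\nu{2\pi}+O(e^{-c\beta}).
$$
This proves the theorem. ∎

## 6 Conclusion

### 6.1 Summary

A single chiral edge mode is stable under weak disorder and weak interactions acting together. At large distances their effect on the two-point function is described by two functions: a deformed edge state $u$ and a deformed time of flight $t$. The equilibrium edge conductance is unchanged. The estimates are deterministic and need no averaging or Diophantine condition. The exponent $\alpha$ and the stretched exponentials have not been optimized.

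### 6.2 Outlook

Three questions are not addressed here.

- The conductance in Theorem 1.2 is Halperin's equilibrium conductance. The response to time-dependent fields would require adding composite sources to the expansion.
- With several edge modes, Lemma 3.3 no longer makes all quartic terms irrelevant. The arguments of [14] suggest that the statistics of the disorder then matter.
- Disorder strong enough to close the bulk gap lies outside the scope of the first integration step.
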